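# On the rationalization of the $T(n)$-local sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, at every prime and every height $n\ge 2$, the rational homotopy of the $T(n)$-local sphere has uncountable dimension in each positive odd degree. The $K(n)$-local sphere has no rational homotopy in positive degrees, so the telescope conjecture fails even after rationalization. The rational classes arise from explicit torsion elements of unbounded order, obtained by evaluating the circle transfer on characters of the chromatic cyclotomic tower. We detect these elements using cyclotomic redshift, the Lichtenbaum–Quillen bounds of Burklund–Hahn–Levy–Schlank, and a finiteness theorem for $\mathrm{TC}^-$ of $\mathrm{BP}\langle n-1\rangle$.

## 1. Introduction

The $v_n$-periodic families in the stable homotopy groups of spheres are governed by the telescopic sphere $L_{T(n)}S^0$. What one can usually compute is its further localization $L_{K(n)}S^0$, whose size is now well understood. Barthel, Schlank, Stapleton and Weinstein [BSSW] proved that $\mathbb Q\otimes\pi_*L_{K(n)}S^0$ is an exterior $\mathbb Q_p$-algebra on classes of degrees $-1,-3,\dots,1-2n$. In particular it vanishes in positive degrees. The groups $\pi_dL_{K(n)}S^0$ have since been shown to be finitely generated over $\mathbb Z_p$ [OAIa]. For recent work on the related chromatic splitting conjecture, see [BMR+] and [OAIb].

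Far less is known about $L_{T(n)}S^0$. The two spheres agree for $n=1$, by work of Mahowald and Miller. For $n\geq2$, Burklund, Hahn, Levy and Schlank [BHLS] proved that the two localizations differ. They detect the difference after smashing with a finite torsion complex. This leaves open whether the difference is torsion, in which case the computation of [BSSW] would hold for the telescopic sphere as well. We show that it does not.

**Theorem A.** *Let $p$ be any prime and let $n\ge2$. For every odd integer $d>0$, the $\mathbb Q_p$-vector space*
$$\mathbb Q\otimes\pi_dL_{T(n)}S^0$$
*has uncountable dimension.*

Thus $L_{T(n)}S^0\to L_{K(n)}S^0$ is a rational equivalence only for $n\le1$. It also follows that there is no telescopic form of chromatic splitting at any height $n\geq 2$, even up to extensions and retracts. Indeed, $L^f_{n-1}L_{T(n)}S^0$ has unbounded rational homotopy, so it does not lie in the thick subcategory generated by the spectra $L^f_iS^0_p$.

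Theorem A comes from explicit classes. The cyclotomic tower of $L_{T(n)}S^0$ has Galois group $\mathbb Z_p^\times$ [CSY]. So a finite order character $\lambda$ of this group turns a stable cohomotopy class of $\mathbb{CP}^\infty$ into an element of $\pi_*L_{T(n)}S^0$. Applying this to a circle transfer class of degree $2s-1$ gives an element $\tau_s(\lambda)$; see Definition 2.3.1.

**Theorem B.** *Let $p$ be any prime, let $n\ge 2$ and let $s\ge1$.*

1. *Each $\tau_s(\lambda)\in\pi_{2s-1}L_{T(n)}S^0$ is torsion and maps to zero in $\pi_{2s-1}L_{K(n)}S^0$.*
2. *For every $m\ge0$ there is a generalized Moore spectrum $U$ of type $n$ such that $p^m\tau_s(\lambda)$ is nonzero in $\pi_{2s-1}(U\otimes L_{T(n)}S^0)$ for all $\lambda$ of sufficiently large conductor.*

*In particular, the order of $\tau_s(\lambda)$ tends to infinity with the conductor of $\lambda$.*

There is an obstacle to extracting rational information from [BHLS]. Their comparison with a trivial action holds modulo $U$ only at levels of the cyclotomic tower that are high relative to $U$, and no single level is known to work for all $U$. The classes $\tau_s(\lambda)$ avoid this problem, because restricting one up the tower gives a class of the same kind. We may therefore detect them at a level depending on $m$.

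The detection reduces to a statement about $R=\mathrm{BP}\langle n-1\rangle$ with no group action. Below, $v$ is a $v_n$-self map of $U$ and $\mathrm{MW}$ is the even cyclotomic base of Hahn–Raksit–Wilson.

**Theorem C.** *For every integer $d$, the map*
$$v^{-1}\pi_d(U\otimes \mathrm{TC}^-(R))\longrightarrow v^{-1}\pi_d(U\otimes\mathrm{TC}^-(R/\mathrm{MW}))$$
*has finite image.*

Theorem C plays a role like that of Tate's theorem $H^0(\Gamma_K,C(j))=0$, $j\neq0$, in [BSSW].

**Relation to earlier work.** We rely on the structure of $\mathrm{THH}(R)$ found by Hahn and Wilson [HW], on cyclotomic redshift [BMCSY], and on the Adams operations and boundedness theorem of [BHLS]. Two ideas also come from [BHLS]: testing the cyclotomic tower in $\mathrm{TC}(R^{hp^k\mathbb Z})$, and trivializing the action for large $k$. The proof of Theorem C is a valuation-theoretic version of the Frobenius induction of Bökstedt–Madsen [BM] and Ausoni–Rognes [AR].

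In [BHLS, §1.5] the authors announce forthcoming work with Carmeli and Yanovski. It is to show that the telescopic Picard group is large, and that some homotopy group of each telescope is infinitely generated. I have not seen that work. Corollary 5.3.1 gives infinite generation in specified degrees. To my knowledge, Theorems A and B are new.

We do not determine the rational homotopy of $L_{T(n)}S^0$ in even or negative degrees.

**Outline of the document.** In Section 2 we construct the classes $\tau_s(\lambda)$, prove Theorem B(1), and deduce Theorem A from Theorem B. Section 3 states the results from algebraic $K$-theory that we use and puts them in the required form. Section 4 proves Theorem C and derives a nonvanishing statement for the circle transfer. Section 5 completes the proof of Theorem B.

## 2. Telescopic homotopy theory

### 2.1. Conventions.

Fix $p$ and $n\ge2$. Spectra are $p$-complete, and group actions are in the Borel sense. We write $\mathbb T$ for the circle group. A map of $G$-spectra is *unital* if it is a map under $S^0$ with the trivial action. If $Z$ is a $G$-spectrum under $S^0$ and $t\in\pi_*(S^0)^{hG}$, we write $t\cdot1$ for the image of $t$ in $\pi_*Z^{hG}$. Unital maps preserve such classes.

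Let $I=(p,v_1,\dots,v_{n-1})$. By the periodicity theorem [HS], there are generalized Moore spectra $U$ with
$$\mathrm{BP}_*U=\mathrm{BP}_*/J,\qquad J=(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}}),$$
for arbitrarily large $i_0$, together with self maps $v$ inducing multiplication by a power $v_n^{i_n}$. For any spectrum $Z$ we have $U\otimes L_{T(n)}Z\simeq v^{-1}U\otimes Z$. We regard elements of $\pi_*Z$ as elements of $\pi_*(U\otimes Z)$ via the bottom cell.

Suppose $Z$ is a complex orientable ring and $p,v_1,\dots,v_{n-1}$ is a regular sequence on $\pi_*Z$. Then $\pi_*(U\otimes Z)=\pi_*Z/J$, and $v$ acts as $v_n^{i_n}$. Both $J$ and $v_n^{i_n}$ mod $J$ are invariant, so this description does not depend on the orientation.

### 2.2. The circle transfer.

Let $S(\mathbb C^s)$ be the unit sphere with its scalar $\mathbb T$-action. Collapsing $S(\mathbb C^{s-1})$ gives a $\mathbb T$-equivariant map
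$$\Sigma^\infty_+S(\mathbb C^s)\longrightarrow\Sigma^{2s-2}\Sigma^\infty_+\mathbb T\simeq\Sigma^{2s-1}D(\mathbb T_+).\tag{2.2.1}$$

**Lemma 2.2.2.** *For each $s\geq1$ there are a $\mathbb T$-equivariant map $\rho\colon S^{2s-1}\to\Sigma^\infty_+S(\mathbb C^s)$, with trivial action on the source, and a nonzero integer $\delta$, with the following properties.*

1. *The composite of $\rho$ with (2.2.1) is $\delta$ times the suspension of the unit $S^0\to D(\mathbb T_+)$.*
2. *Let $t_s\in\pi_{2s-1}(S^0)^{h\mathbb T}$ be the composite of $\rho$ with the projection $\Sigma^\infty_+S(\mathbb C^s)\to S^0$. Then $t_s$ restricts to zero on the trivial subgroup, and to a torsion class on every finite subgroup.*

*Proof.* Since $S(\mathbb C^s)$ is a finite free $\mathbb T$-complex, the norm is an equivalence
$$\Sigma\Sigma^\infty_+\mathbb{CP}^{s-1}\simeq(\Sigma^\infty_+S(\mathbb C^s))^{h\mathbb T}.$$
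Under it, (2.2.1) corresponds to projection onto the top cell. The stable Hurewicz map is a rational isomorphism, so some class in $\pi_{2s-2}\Sigma^\infty_+\mathbb{CP}^{s-1}$ has nonzero degree on that cell. This gives (1).

Multiplying $\rho$ by the order of $\pi_{2s-1}S^0$, we may assume that $t_s$ vanishes on the trivial subgroup. For a finite subgroup $C$, the norm for $C$ is also an equivalence on $\Sigma^\infty_+S(\mathbb C^s)$. By naturality of the norm, the restriction of $t_s$ comes from the finite group $\pi_{2s-1}\Sigma^\infty_+BC$. ∎

Fix $\rho$, $\delta$ and $t_s$. For a character $\lambda\colon G\to\mathbb T$, let $t_s(\lambda)\in\pi_{2s-1}(S^0)^{hG}$ be the pullback of $t_s$.

### 2.3. Classes from the cyclotomic tower.

For each height $h\ge1$, Carmeli, Schlank and Yanovski [CSY] construct compatible $(\mathbb Z/p^r)^\times$-Galois extensions $L_{T(h)}S^0[\omega_{p^r}]$ of $L_{T(h)}S^0$. After $K(h)$-localization, these correspond to a surjective character $\chi$ from the extended Morava stabilizer group to $\mathbb Z_p^\times$. On $\mathcal O_D^\times$, this character is the reduced norm, up to inversion.

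Let $\Delta\subset\mathbb Z_p^\times$ be the group of roots of unity of order prime to $p$, and put $\Gamma=1+p\mathbb Z_p=\mathbb Z_p^\times/\Delta$. Then
$$\mathcal S_r^{(h)}=L_{T(h)}S^0[\omega_{p^r}]^{h\Delta}$$
is Galois over $L_{T(h)}S^0$ with group $\Gamma_r=\Gamma/(1+p^r\mathbb Z_p)$.

By a *character of $\Gamma$* we mean a continuous homomorphism $\lambda\colon\Gamma\to\mathbb T$, required to be trivial on $-1$ if $p=2$. Its *conductor* is $p^r$, where $r\geq1$ is minimal such that $\lambda$ factors through $\Gamma_r$.

**Definition 2.3.1.** If $\lambda$ factors through $\Gamma_r$, set
$$\tau_s(\lambda)=t_s(\lambda)\cdot1\in\pi_{2s-1}(\mathcal S_r^{(n)})^{h\Gamma_r}=\pi_{2s-1}L_{T(n)}S^0.$$
This is independent of $r$.

*Proof of Theorem B(1).* The class is torsion by Lemma 2.2.2. The character $\lambda$ factors through $\Gamma/\text{torsion}\cong\mathbb Z_p$. Let $E'$ be the corresponding $\mathbb Z_p$-extension of $L_{K(n)}S^0$. By [DH] we have $L_{K(n)}S^0\simeq(E')^{h\mathbb Z}$ for a dense subgroup $\mathbb Z\subset\mathbb Z_p$, and $\tau_s(\lambda)$ maps to $t_s(\lambda|_{\mathbb Z})\cdot1$. Every map $B\mathbb Z\to B\mathbb T$ is null, so this class vanishes by Lemma 2.2.2(2). ∎

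### 2.4. The proof of Theorem A assuming Theorem B.

Let $M=\pi_{2s-1}L_{T(n)}S^0$ and $\widehat M=\lim_jM/p^jM$. Since $M$ is derived $p$-complete, it surjects onto $\widehat M$. The groups $\pi_*(U\otimes L_{T(n)}S^0)$ are killed by a power of $p$. So Theorem B shows that the torsion subgroup of $\widehat M$ has unbounded exponent.

Suppose that countably many elements $e_1,e_2,\dots$ of $\widehat M$ span $\mathbb Q\otimes\widehat M$ over $\mathbb Q_p$. Then $\widehat M$ is the union of the closed subgroups
$$M_j=\{y: p^jy\in\mathbb Z_pe_1+\dots+\mathbb Z_pe_j\}.$$
By Baire's theorem some $M_j$ is open. Hence $p^{j'}\widehat M$ is finitely generated for some $j'$, and the torsion of $\widehat M$ has bounded exponent. This is a contradiction. Therefore $\mathbb Q\otimes\widehat M$, and with it $\mathbb Q\otimes M$, has uncountable dimension. ∎

## 3. $K$-theoretic prerequisites

### 3.1. Truncated Brown–Peterson spectra.

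Let $R$ be the $\mathbb E_3$-$\mathrm{MU}$-algebra form of $\mathrm{BP}\langle n-1\rangle$ used in [BHLS], as constructed in [HW]. Put $X=\mathrm{THH}(R)$. Let $E$ be Lubin–Tate theory of height $n-1$ over $\overline{\mathbb F}_p$.

**Theorem 3.1.1.**

1. ([HW, §4].) *The fiber of the Frobenius $U\otimes X\to U\otimes X^{tC_p}$ is bounded above.*
2. ([BHLS, §5].) *The $\mathbb E_1$-ring $R$ carries a $\mathbb Z$-action by Adams operations. For some $k_0$ there is a $p^{k_0}\mathbb Z$-equivariant equivalence of $\mathbb E_1$-rings*
$$L_{T(n-1)}R\simeq E^{h(\mu_{p^{n-1}-1}\rtimes\widehat{\mathbb Z})}.$$
*Here $\widehat{\mathbb Z}$ lifts $\mathrm{Gal}(\overline{\mathbb F}_p/\mathbb F_p)$, and $\mathbb Z$ acts on $E$ through a central element $\gamma\in\mathbb Z_p^\times$ of infinite order.*
3. ([BHLS, §1.3], cyclotomic asymptotic constancy.) *Let $V$ be a finite spectrum of type $n+1$. For all $k\gg0$, the spectrum $V\otimes\mathrm{TR}(R^{hp^k\mathbb Z})$ is bounded, and there is an equivalence of cyclotomic spectra*
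$$V\otimes\mathrm{THH}(R^{hp^k\mathbb Z})\simeq V\otimes\mathrm{THH}(R^{B\mathbb Z}).$$

For a power $q$ of $p$, let $\mathbb W_q$ be the spherical Witt vectors of $\mathbb F_q$, with trivial $\mathbb Z$-action. Given $k$, $i$ and $q$, we write
$$A=(R\otimes\mathbb W_q)^{hp^{k+i}\mathbb Z},\qquad C=p^k\mathbb Z/p^{k+i}\mathbb Z.\tag{3.1.2}$$
The group $C$ acts on the $\mathbb E_1$-ring $A$.

### 3.2. The cyclotomic tower in $K$-theory.

We use two further theorems.

- *Cyclotomic redshift* [BMCSY]. For a $T(n-1)$-local commutative ring $B$, there is a natural $(\mathbb Z/p^r)^\times$-equivariant equivalence of algebras $L_{T(n)}K(B[\omega_{p^r}])\simeq L_{T(n)}K(B)[\omega_{p^r}]$. The roots of unity have height $n-1$ on the left and height $n$ on the right.
- *Purity* [LMMT, CMNN]. The functor $L_{T(n)}K$ inverts maps of $\mathbb E_1$-rings that are $T(n-1)\oplus T(n)$-equivalences.

**Proposition 3.2.1.** *There is an integer $e$ with the following property. Let $k>k_0$, let $i\ge1$, and put $r=k+e+i$. Then there are a power $q$ of $p$, an isomorphism*
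$$C\cong(1+p^{r-i}\mathbb Z_p)/(1+p^r\mathbb Z_p)\subset\Gamma_r,$$
*and a unital $C$-equivariant map $\mathcal S_r^{(n)}\to L_{T(n)}\mathrm{TC}(A)$.*

*Proof.* The element $\chi(\gamma)=\gamma^{\pm(n-1)}$ has infinite order. So there is an $e$ such that, for every $k\ge1$, the image of $\gamma^{p^k}$ in $\Gamma$ topologically generates $1+p^{k+e}\mathbb Z_p$. This gives the isomorphism.

Choose $f\ge1$ with $\chi(f\widehat{\mathbb Z})\subset1+p^r\mathbb Z_p$, and put $q=p^f$. The character $\chi$ sends $\mu_{p^{n-1}-1}$ into $\Delta$. Hence Theorem 3.1.1(2) gives a $p^k\mathbb Z$-equivariant ring map
$$\mathcal S_r^{(n-1)}\longrightarrow E^{h(\mu_{p^{n-1}-1}\rtimes f\widehat{\mathbb Z})}\simeq L_{T(n-1)}(R\otimes\mathbb W_q).$$
The action on the source factors through $C$, so we obtain a $C$-equivariant ring map $\mathcal S_r^{(n-1)}\to L_{T(n-1)}A$. Since $A$ is $T(n)$-acyclic, purity and the cyclotomic trace give unital $C$-equivariant maps
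$$L_{T(n)}K(\mathcal S_r^{(n-1)})\to L_{T(n)}K(L_{T(n-1)}A)\simeq L_{T(n)}K(A)\to L_{T(n)}\mathrm{TC}(A).$$

Finally, applying redshift to $B=L_{T(n-1)}S^0$ and taking $\Delta$-fixed points gives a unital $\Gamma_r$-equivariant map
$$\mathcal S_r^{(n)}\to L_{T(n)}K(L_{T(n-1)}S^0[\omega_{p^r}])^{h\Delta}.$$
Its target is $L_{T(n)}K(\mathcal S_r^{(n-1)})$. For $p=2$ this holds because $\Delta$ is trivial. For odd $p$ we have $L_{T(n-1)}S^0[\omega_{p^r}]=\mathcal S_r^{(n-1)}[\omega_p]$, and we apply redshift again with $B=\mathcal S_r^{(n-1)}$. ∎

### 3.3. A uniform bound on $v$-torsion.

**Proposition 3.3.1.** *There are integers $N$ and $k_1$, depending only on $(U,v)$, such that the following holds for all $k\ge k_1$, all $i$ and all $q$. If $d\ge0$ and $y\in\pi_d(U\otimes\mathrm{TC}(A))^{hC}$ maps to zero in $\pi_d(U\otimes L_{T(n)}\mathrm{TC}(A))^{hC}$, then $v^Ny=0$.*

*Proof.* Put $V=U/v$. By Theorem 3.1.1(3), there are $b$ and $k_1$ such that $V\otimes\mathrm{TR}(R^{hp^k\mathbb Z})$ has homotopy only in degrees $\le b$, for every $k\ge k_1$.

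We have $\mathrm{THH}(\mathbb W_q)\simeq\mathbb W_q$ with trivial $\mathbb T$-action. Its Frobenius is the canonical map composed with the Frobenius automorphism of $\mathbb W_q$. In the equalizer defining $\mathrm{TR}$, conjugate the $j$th factor by the $j$th power of this automorphism. This gives
$$\mathrm{TR}(A)\simeq\mathrm{TR}(R^{hp^{k+i}\mathbb Z})\otimes\mathbb W_q.$$
The spectrum $\mathbb W_q$ is a finite sum of copies of $S^0$, and $\mathrm{TC}$ is the fiber of a self map of $\mathrm{TR}$. So $V\otimes\mathrm{TC}(A)$ also has homotopy only in degrees $\le b$.

The fiber of $U\otimes\mathrm{TC}(A)\to v^{-1}U\otimes\mathrm{TC}(A)$ is the filtered colimit of the spectra $\Sigma^{-j|v|-1}(U/v^j)\otimes\mathrm{TC}(A)$. Each is built from negative shifts of $V\otimes\mathrm{TC}(A)$. Thus the fiber has homotopy only in degrees $\le b$, and so do its $C$-fixed points. Any $N$ with $N|v|>b$ has the required property. ∎

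### 3.4. Relative topological Hochschild homology.

Hahn, Raksit and Wilson [HRW, §§3–4] construct a connective, complex orientable $\mathbb E_\infty$-ring $\mathrm{MW}$ of finite type with an $\mathbb E_\infty$-map to $\mathrm{MU}$. It has the following properties.

- The ring $\pi_*\mathrm{MW}$ is polynomial on even generators, and $\pi_*(\mathrm{MW}\otimes\mathrm{MW})$ is polynomial over it on even generators.
- With the trivial $\mathbb T$-action, $\mathrm{MW}$ is a cyclotomic $\mathbb E_\infty$-ring in such a way that the augmentation $\mathrm{THH}(\mathrm{MW})\to\mathrm{MW}$ is cyclotomic.

Write $Y_B=\mathrm{THH}(R/B)$, where $B$ is one of the four rings in the diagram
$$\mathrm{MW}\longrightarrow\mathrm{MW}\otimes\mathrm{MU}\longleftarrow\mathrm{MU}\rightrightarrows\mathrm{MU}\otimes\mathrm{MU}.\tag{3.4.1}$$
Each $Y_B$ is an $\mathbb E_2$-ring with $\mathbb T$-action under $X$. The map $X\to Y_{\mathrm{MW}}$ is a map of cyclotomic rings.

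**Lemma 3.4.2.** *Each $\pi_*Y_B$ is even and free over $\pi_*R$. Each arrow in (3.4.1) makes the homotopy of its target free over the homotopy of its source, on a basis containing $1$.*

*Proof.* Let $B,B'\in\{\mathrm{MU},\mathrm{MW}\}$. The map $\pi_*B\to\pi_*R$ is a surjection of polynomial rings, so its kernel is generated by a regular sequence. Thus $\pi_*(R\otimes_BR)$ is exterior over $\pi_*R$ on odd classes. Their squares vanish because the ring is graded commutative and torsion free.

The Künneth spectral sequence for $Y_B=R\otimes_{R\otimes_BR}R$ therefore starts with a divided power algebra over $\pi_*R$ on even classes, and it collapses.

In the same way, $\pi_*\mathrm{THH}(B')$ is exterior over $\pi_*B'$ on odd classes. These act by zero on $\pi_*Y_B$. So the Künneth spectral sequence for $Y_{B\otimes B'}=Y_B\otimes_{\mathrm{THH}(B')}B'$ starts with a divided power algebra over $\pi_*Y_B$ on even classes, and it too collapses. ∎

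**Theorem 3.4.3** ([HW, §§2.5, 5, 6.1])**.**

1. *The ring $\pi_*Y_{\mathrm{MU}}$ is polynomial over $\pi_*R$, and one of the generators is a class $\sigma^2v_n$ of degree $2p^n$. In the homotopy fixed point spectral sequence for $\mathbb T$, the class $v_n$ is detected by $\sigma^2v_n$ times the generator of $H^2(B\mathbb T)$.*
2. *The equalizer of the two maps $\pi_*Y_{\mathrm{MU}}/I\rightrightarrows\pi_*Y_{\mathrm{MU}\otimes\mathrm{MU}}/I$ is $\mathbb F_p[\sigma^2v_n]$.*

Part (2) describes the zero line of the descent spectral sequence for $\mathrm{THH}(R;\mathbb F_p)$ computed in [HW].

## 4. The Frobenius on $\mathrm{TC}^-(R)$

### 4.1. Leading terms.

Put $\Omega_B=\pi_*Y_B^{h\mathbb T}$, and let $x\in\Omega_B$ be the class of degree $-2$ given by a complex orientation of $B$. By Lemma 3.4.2, $\Omega_B$ is complete for the $x$-adic filtration, with associated graded $(\pi_*Y_B)[x]$. The sequence $p,v_1,\dots,v_{n-1}$ is regular on it. The quotients $\Omega_B/I$ and $\Omega_B/J$ are $x$-adically complete and $x$-torsion free, with associated graded rings $(\pi_*Y_B/I)[x]$ and $(\pi_*Y_B/J)[x]$.

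A nonzero homogeneous element $g\in(\Omega_B/I)[x^{-1}]$ thus has a valuation $\nu(g)=a$ and a *leading term* $x^ay$, with $0\neq y\in\pi_*Y_B/I$. These do not depend on the orientation. Since $Y_B$ is connective,
$$\nu(g)\ge-\tfrac12\deg g.\tag{4.1.1}$$

Elements of $\pi_*B$ of positive degree vanish in $\pi_*R/I=\mathbb F_p$, so they are divisible by $x$ in $\Omega_B/I$. In particular
$$v_n=x\tilde\mu\quad\text{in }\Omega_B/I$$
for a unique $\tilde\mu$. Let $\mu\in\pi_{2p^n}Y_B/I$ be its reduction. The classes $\mu$ are compatible with the maps in (3.4.1). For $B=\mathrm{MU}$, the class $\mu$ is a unit multiple of $\sigma^2v_n$.

By Theorem 3.4.3(1) and Lemma 3.4.2, $\mu$ is a nonzerodivisor for each $B$. Hence $v$ acts injectively on $\Omega_B/I$ and on $\Omega_B/J$. Leading terms extend to $v^{-1}\Omega_B/I$, where $x$ is invertible.

Ordering the monomials in $p,v_1,\dots,v_{n-1}$ lexicographically gives a chain of invariant ideals
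$$J=J_0\subset J_1\subset\dots\subset J_\ell=\mathrm{BP}_*.$$
Here $J_{j+1}/J_j$ is free of rank one over $\mathrm{BP}_*/I$ on a monomial $m_j$ that is invariant modulo $J_j$. By regularity, the induced filtration of $v^{-1}\Omega_B/J$ has graded pieces $(v^{-1}\Omega_B/I)\,m_j$.

A nonzero element $f\in v^{-1}\Omega_B/J$ therefore has a *level* $j$ and a nonzero *symbol* $g\in v^{-1}\Omega_B/I$, defined by $f\equiv gm_j \pmod{J_j}$. By invariance, any map of complex orientable rings preserves this filtration and acts on the graded pieces through its reduction modulo $I$.

From now on, put $Y=Y_{\mathrm{MW}}$ and $\Omega=\Omega_{\mathrm{MW}}$. We say that $g\in v^{-1}\Omega/I$ has *exponent* $\epsilon\in\mathbb Z$ if its leading term is $u\,(x\mu)^bx^\epsilon$ for some $u\in\mathbb F_p^\times$ and $b\in\mathbb Z$. A general element has no exponent.

Let $F_d\subset v^{-1}\Omega/J$ be the image of $v^{-1}\pi_d(U\otimes X^{h\mathbb T})$. Theorem C says that $F_d$ is finite.

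**Lemma 4.1.2.** *The symbol of every nonzero $f\in F_d$ has an exponent.*

*Proof.* After multiplying by a power of $v$, we may assume that $f$ is the image of a class in $\pi_*(U\otimes X^{h\mathbb T})$. This class has images $f_B\in\Omega_B/J$ that are compatible with (3.4.1). By Lemma 3.4.2, each map in that diagram is injective on $\pi_*Y_B/I$. It therefore preserves levels, and it preserves leading terms of symbols.

So the symbols of the $f_B$ have leading terms $x^ay_B$, with the same $a$ and with compatible $y_B$. Theorem 3.4.3(2) gives $y_{\mathrm{MU}}=u\mu^b$. Comparing images in $\pi_*Y_{\mathrm{MW}\otimes\mathrm{MU}}/I$, we get $y_{\mathrm{MW}}=u\mu^b$. The exponent is $a-b$. ∎

### 4.2. Frobenius multiplies exponents.

The cyclotomic structure on $Y$ gives a ring map
$$\varphi\colon\Omega\longrightarrow\pi_*(Y^{tC_p})^{h\mathbb T}=\Omega[x^{-1}]^\wedge_p.$$
By invariance it fixes $v_n$ modulo $I$ and $v_n^{i_n}$ modulo $J$. It thus induces endomorphisms $\Phi$ of $v^{-1}\Omega/I$ and of $v^{-1}\Omega/J$.

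**Lemma 4.2.1.** *If $g\in v^{-1}\Omega/I$ has exponent $\epsilon$, then $\Phi(g)$ is nonzero and has exponent $p^n\epsilon$.*

*Proof.* The class $x$ is an Euler class of the standard character. So $\varphi(x)$ is an Euler class of the standard character of $\mathbb T/C_p$, and $\varphi(x)=w\cdot[p](x)$ for a unit $w$ of degree zero. Applying (4.1.1) to $w$ and $w^{-1}$ shows that the leading term of $w$ lies in $\mathbb F_p^\times$.

Modulo $I$, the series $[p](x)$ equals $v_nx^{p^n}$ plus higher terms, all of whose coefficients are divisible by $x$. Hence, up to a scalar in $\mathbb F_p^\times$, the leading term of $\varphi(x)$ is $x^{p^n+1}\mu$. We also have $\varphi(x)\varphi(\tilde\mu)=v_n=x\tilde\mu$, and $\mu$ is a nonzerodivisor. So the leading term of $\varphi(\tilde\mu)$ is $x^{-p^n}$, again up to a scalar.

Since $\Phi$ fixes $v_n$, we may assume that $g\in\Omega/I$. Write
$$g=u\,x^a\tilde\mu^b+x^{a+1}g',\qquad \epsilon=a-b,\qquad\deg g'=2bp^n+2.$$
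The image of the first summand has as leading term a nonzero scalar multiple of
$$x^{a(p^n+1)-bp^n}\mu^a=(x\mu)^a\,x^{p^n\epsilon}.$$
By (4.1.1), the image of the second summand has valuation at least
$$(a+1)(p^n+1)-(bp^n+1)=a(p^n+1)-bp^n+p^n.$$
This is strictly larger, which proves the lemma. ∎

### 4.3. The proof of Theorem C.

The spectrum $X$ is an $R$-module, so $X$ and its homotopy orbits are $T(n)$-acyclic. Hence the canonical map $X^{h\mathbb T}\to X^{t\mathbb T}$ is a $T(n)$-equivalence.

Homotopy fixed points preserve boundedness above, and $X^{t\mathbb T}\simeq(X^{tC_p})^{h\mathbb T}$ after $p$-completion [NS, §II.4]. So Theorem 3.1.1(1) shows that the Frobenius $X^{h\mathbb T}\to X^{t\mathbb T}$ is also a $T(n)$-equivalence.

Thus $\mathrm{can}^{-1}\circ\varphi$ is an automorphism of $v^{-1}\pi_d(U\otimes X^{h\mathbb T})$. It is compatible with $\Phi$, so
$$\Phi(F_d)=F_d.$$

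Let $f\in F_d$ be nonzero. For each $j$ we can write $f=\Phi^j(f')$ with $f'\in F_d$. By Lemmas 4.1.2 and 4.2.1, the elements $f$ and $f'$ have the same level, and the exponent of the symbol of $f$ is $p^{nj}$ times that of $f'$. This holds for every $j$, so the exponent is zero.

The symbol of every nonzero element of $F_d$ therefore has leading term $u(x\mu)^b$, where $b$ is determined by $d$ and the level. Taking the coefficient $u$ embeds each graded piece of $F_d$ into $\mathbb F_p$. Hence $F_d$ has at most $p^\ell$ elements. ∎

### 4.4. Nonvanishing of the circle transfer.

Let $\kappa_c\colon\mathbb T\to\mathbb T$ be the character $z\mapsto z^{p^c}$.

**Lemma 4.4.1.** *For every $c\ge0$, the spectrum $X^{hC_{p^c}}$ is $T(n)$-acyclic.*

*Proof.* The case $c=0$ was noted above. For $c>0$, the map
$$X^{hC_{p^c}}\to X^{tC_{p^c}}\simeq(X^{tC_p})^{hC_{p^{c-1}}}$$
has $T(n)$-acyclic fiber $X_{hC_{p^c}}$; the equivalence is from [NS, §II.4]. By Theorem 3.1.1(1), the target is $T(n)$-equivalent to $X^{hC_{p^{c-1}}}$. The claim follows by induction. ∎

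**Proposition 4.4.2.** *Suppose that $p^{i_0}$ does not divide $\delta p^m$. For every $N\geq 0$ there is a $c$ such that*
$$v^Np^m\,t_s(\kappa_c)\cdot1\ne0\quad\text{in }\pi_*(U\otimes X^{h\mathbb T}).$$

*Proof.* Suppose that this class vanishes for every $c$. Put $d=2s+N|v|$. By Theorem C, there is an $N'$ with $v^{N'}F_d\subset\Omega/J$. Note that $N'$ does not depend on $c$.

Fix $c$, write $\kappa=\kappa_c$, and consider the cofiber sequence of $\mathbb T$-spectra
$$\Sigma^\infty_+S(s\kappa)\longrightarrow S^0\xrightarrow{\ a\ }S^{s\kappa}.$$
By assumption, the class $v^Np^m\kappa^*\rho\cdot1$ is the boundary of a class
$$w\in\pi_d(U\otimes X\otimes S^{s\kappa})^{h\mathbb T}.$$

The boundary map followed by the pullback of (2.2.1) is a map
$$\mathrm{res}\colon S^{s\kappa}\longrightarrow\Sigma^{2s}D\big((\mathbb T/C_{p^c})_+\big),\qquad\mathrm{res}\circ a=0.$$
By Lemma 2.2.2(1),
$$\mathrm{res}(w)=\pm\delta p^mv^N\cdot1\in\pi_*(U\otimes X)^{hC_{p^c}}.\tag{4.4.3}$$

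The cofiber of $a$ is built from finitely many shifts of $D((\mathbb T/C_{p^c})_+)$. By Lemma 4.4.1, the map $a\colon X^{h\mathbb T}\to(X\otimes S^{s\kappa})^{h\mathbb T}$ is therefore a $T(n)$-equivalence. So after inverting $v$ we have $w=a(z)$ for some $z\in v^{-1}\pi_d(U\otimes X^{h\mathbb T})$.

Let $w_Y$ and $z_Y$ be the images of these classes under $X\to Y$. Then $z_Y\in F_d$, so $v^{N'}z_Y\in\Omega/J$. By the Thom isomorphism, $\pi_*(U\otimes Y\otimes S^{s\kappa})^{h\mathbb T}$ is a shift of $\Omega/J$, on which $v$ acts injectively. Hence the equality
$$v^{N'}w_Y=a(v^{N'}z_Y)$$
holds without inverting $v$. Applying $\mathrm{res}$ and using (4.4.3), we find that $\delta p^mv^{N+N'}\cdot1$ vanishes in $\pi_*(U\otimes Y)^{hC_{p^c}}$. By the Gysin sequence,
$$\delta p^mv^{N+N'}\in[p^c](x)\cdot\Omega/J.$$

This holds for every $c$. We have $[p^c](x)\in(p,x)^{c+1}$, the element $p$ is nilpotent in $\Omega/J$, and $\Omega/J$ is $x$-adically separated. So $\delta p^mv^{N+N'}=0$, and hence $\delta p^m=0$, in $\Omega/J$. But $\Omega/J$ maps to $\pi_*Y/J$, which is $\mathbb Z/p^{i_0}$ in degree zero. This is a contradiction. ∎

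## 5. Proof of Theorem B

It remains to carry Proposition 4.4.2 from $R$ to the rings $A$ of (3.1.2). We do this through finite approximations of $R$, on which the Adams operations eventually act trivially.

### 5.1. Finite approximations.

By [Bur, Theorem 1.5], the Moore spectra $S^0/p^{2i}$ for $i\ge2$ form a tower of $\mathbb E_1$-rings. Put
$$\bar R_i=\tau_{\le i}(R\otimes S^0/p^{2i}).$$

**Lemma 5.1.1.** *Fix $c\ge0$. Every nonzero class in $\pi_*(U\otimes X^{h\mathbb T})$ has nonzero image in $\pi_*(U\otimes\mathrm{THH}(\bar R_i))^{hC_{p^{c+i}}}$ for some $i\geq 2$.*

*Proof.* The cofibers of the maps $S^0\to S^0/p^{2i}$ form a tower of spheres with transition maps of degree $p^2$. This tower is pro-zero after smashing with $U$. So for each $j$, the map $U\otimes R^{\otimes j}\to\{U\otimes\bar R_i^{\otimes j}\}_i$ is a pro-isomorphism on every homotopy group.

Each homotopy group of the cyclic bar construction depends only on a finite skeleton. Hence
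$$U\otimes X\simeq\lim_i\tau_{\le i}(U\otimes\mathrm{THH}(\bar R_i)).$$
The map $\operatorname{colim}_i\Sigma^\infty_+\mathbb T/C_{p^{c+i}}\to S^0$ is a $p$-adic equivalence, so
$$U\otimes X^{h\mathbb T}\simeq\lim_i\big(\tau_{\le i}(U\otimes\mathrm{THH}(\bar R_i))\big)^{hC_{p^{c+i}}}.$$
Every term of this tower has finite homotopy groups. So $\lim^1$ vanishes, and the lemma follows. ∎

**Lemma 5.1.2.** *For each $i\geq 2$ there is an $M\ge1$ such that $R\to\bar R_i$ refines to an $M\mathbb Z$-equivariant map of $\mathbb E_1$-rings, with trivial action on the target.*

*Proof.* The ring $R$ is connective of finite type with $\pi_0R=\mathbb Z_p$. It is therefore built from $S^0$ by attaching finitely many $\mathbb E_1$-cells in each dimension. The ring $\bar R_i$ has finitely many nonzero homotopy groups, all finite. So the set of homotopy classes of $\mathbb E_1$-maps $R\to\bar R_i$ is finite.

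The group $\mathbb Z$ permutes this set, so some $M\geq 1$ fixes the class of the given map. Since $B(M\mathbb Z)$ is a circle, a homotopy witnessing this is exactly an equivariant refinement. ∎

### 5.2. Evaluation at a loop.

Fix $c$ and $i$. Let $M=M'p^{k_2}$ be as in Lemma 5.1.2, with $p\nmid M'$. Let $H=C_{p^{c+i}}\subset\mathbb T$.

**Lemma 5.2.1.** *Let $k\ge k_2$, let $q$ be arbitrary, and let $A$ and $C$ be as in (3.1.2). For every faithful character $\lambda$ of $C$, there are a homomorphism $\theta\colon H\to C$ with $\lambda\theta=\kappa_c|_H$ and a unital $H$-equivariant map*
$$\mathrm{THH}(A)\longrightarrow\mathrm{THH}(\bar R_i).$$
*Here $H$ acts on the source through $(\mathrm{incl},\theta)\colon H\to\mathbb T\times C$, and on the target through $\mathbb T$.*

*Proof.* Identify $C$ with $M'p^k\mathbb Z/M'p^{k+i}\mathbb Z\cong\mathbb Z/p^i$. Restricting the action to $M'p^k\mathbb Z$ and applying Lemma 5.1.2 gives a $C$-equivariant ring map
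$$A\longrightarrow\bar R_i\otimes\mathbb W_q\otimes(S^0)^{P},\qquad P=\mathbb R/p^i\mathbb Z,$$
where $C$ acts on the circle $P$ by translation.

The functor $\mathrm{THH}$ is symmetric monoidal, and $\mathrm{THH}(\mathbb W_q)\simeq\mathbb W_q$ has a unital $\mathbb T$-equivariant map to $S^0$. It therefore suffices to find $\theta$ and a unital $H$-equivariant map $\mathrm{THH}((S^0)^P)\to S^0$.

Write $\lambda(g)=\exp(2\pi\sqrt{-1}\,ag/p^i)$, and choose an integer $u$ with $ua\equiv1\pmod{p^i}$. Identify $\mathbb T$ with $\mathbb R/\mathbb Z$, and consider the loop
$$l\colon\mathbb T\to P,\qquad l(z)=up^{c+i}z.$$
It restricts to a homomorphism $\theta\colon H\to\mathbb Z/p^i=C$, and $\lambda\theta=\kappa_c|_H$.

The group $\mathbb T\times C$ acts on loops by $((y,g)\cdot l)(z)=l(z-y)+g$, and the graph of $\theta$ fixes $l$. Now $\mathrm{THH}((S^0)^P)$ is the colimit over $\mathbb T$ of the constant diagram at $(S^0)^P$ in $\mathbb E_\infty$-rings. Evaluation at the points $l(z)$ defines an $\mathbb E_\infty$-map from this colimit to $S^0$. It is equivariant for the stabilizer of $l$, hence for $H$. ∎

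### 5.3. Conclusion of the proof.

*Proof of Theorem B(2).* Given $s$ and $m$, we make the following choices in order.

1. Choose $(U,v)$ such that $p^{i_0}\nmid\delta p^m$.
2. Choose $N$ and $k_1$ as in Proposition 3.3.1.
3. Choose $c$ as in Proposition 4.4.2.
4. By Lemma 5.1.1, choose $i$ such that, with $H=C_{p^{c+i}}$,
$$v^Np^m\,t_s(\kappa_c|_H)\cdot1\ne0\quad\text{in }\pi_*(U\otimes\mathrm{THH}(\bar R_i))^{hH}.\tag{$*$}$$
5. Choose $k_2$ as in Section 5.2.

Let $\lambda$ be any character of $\Gamma$ whose conductor $p^r$ satisfies
$$k:=r-e-i>\max(k_0,k_1,k_2).$$
Take $q$, $A$ and $C\subset\Gamma_r$ as in Proposition 3.2.1. Since $\lambda$ has conductor $p^r$, its restriction to $C$ is faithful. That proposition gives a map
$$L_{T(n)}S^0\simeq(\mathcal S_r^{(n)})^{h\Gamma_r}\longrightarrow(\mathcal S_r^{(n)})^{hC}\longrightarrow(L_{T(n)}\mathrm{TC}(A))^{hC},\tag{$**$}$$
which sends $\tau_s(\lambda)$ to $t_s(\lambda|_C)\cdot1$.

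Suppose that the image of $p^m\tau_s(\lambda)$ under $(**)$ vanishes after smashing with $U$. This image comes from the class $p^m\,t_s(\lambda|_C)\cdot1$ in $\pi_{2s-1}(U\otimes\mathrm{TC}(A))^{hC}$. By Proposition 3.3.1,
$$v^Np^m\,t_s(\lambda|_C)\cdot1=0\quad\text{in }\pi_*(U\otimes\mathrm{TC}(A))^{hC}.$$

Now apply the composite
$$\mathrm{TC}(A)^{hC}\longrightarrow\mathrm{THH}(A)^{h(\mathbb T\times C)}\longrightarrow\mathrm{THH}(A)^{hH}\longrightarrow\mathrm{THH}(\bar R_i)^{hH},$$
whose last two maps come from Lemma 5.2.1. It carries $t_s(\lambda|_C)\cdot1$ to $t_s(\lambda\theta)\cdot1=t_s(\kappa_c|_H)\cdot1$. This contradicts $(*)$.

Hence $p^m\tau_s(\lambda)$ is nonzero in $\pi_{2s-1}(U\otimes L_{T(n)}S^0)$, and indeed remains nonzero under $(**)$. ∎

*Proof of Theorem A.* This follows from Theorem B and Section 2.4. ∎

The last sentence of the proof of Theorem B(2) also shows that the classes $\tau_s(\lambda)$ are independent.

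**Corollary 5.3.1.** *Let $(U,v)$ be a generalized Moore spectrum of type $n\geq2$ with $p^{i_0}\nmid\delta$. Then $\pi_{2s-1}(v^{-1}U)$ is not finitely generated.*

*Proof.* Run the preceding proof with $m=0$. Let $\lambda$ have large conductor $p^r$, and let $\lambda'$ have conductor at most $p^{r-i}$. Then $\lambda'$ is trivial on $C$, so $(**)$ kills $\tau_s(\lambda')$ by Lemma 2.2.2(2). On the other hand, $(**)$ does not kill $\tau_s(\lambda)$ after smashing with $U$.

A sequence of characters with rapidly increasing conductors therefore gives infinitely many distinct elements of $\pi_{2s-1}(v^{-1}U)$. This group is killed by a power of $p$, so it cannot be finitely generated. ∎
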